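# Le Cam's convergence theorem for quantum experiments, and local asymptotic normality for independent and thermal states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the conjecture that weak and strong convergence of quantum statistical experiments coincide for finite parameter sets. Strong convergence always implies weak convergence. A weakly convergent sequence of families of density operators converges strongly if and only if the minimal sufficient algebra of its limit is injective. This condition can fail for pairs of states, but it holds for every Gaussian limit.

We deduce local asymptotic normality, with channels in both directions, for every i.i.d. model that is differentiable in quadratic mean, with no restriction on dimension, rank or spectrum. Where the rank changes, the limit acquires a Poisson factor. We also prove local asymptotic normality for Gibbs states of spin chains at all temperatures, and of lattices of any dimension at high temperature. Finally, we obtain a dimension-free stable no-broadcasting theorem.

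## 1. Introduction

An *experiment* $E=(M,\varphi_\theta:\theta\in\Theta)$ is a family of normal states on a von Neumann algebra. A *channel* is a normal unital completely positive (ucp) map. For $F=(N,\psi_\theta)$ put

$$\delta(E,F)=\inf_{T:N\to M}\ \sup_\theta\|\varphi_\theta\circ T-\psi_\theta\|,\qquad \Delta(E,F)=\max\{\delta(E,F),\delta(F,E)\},$$

where $T$ ranges over channels. We call $E$ and $F$ *equivalent*, written $E\sim F$, if channels convert each exactly into the other. We say $E_n\to E$ *strongly* if $\Delta(E_n,E)\to0$. In that case the optimal risks of all decision problems with bounded loss converge.

Classical asymptotic statistics rests on a theorem of Le Cam [LC]: for finite $\Theta$, strong convergence is equivalent to weak convergence of likelihood ratios. One therefore never needs to construct the channels.

### Previous results

Guţă and Jenčová [GJ] defined quantum weak convergence through moments of Connes cocycles. They proved weak local asymptotic normality (LAN) in finite dimensions, and related weak to strong convergence under additional assumptions. Janssens [J, §6.3.2] records the conjecture that Le Cam's theorem holds in general. He also asks for strong LAN for arbitrary finite-dimensional, continuous-variable and correlated systems.

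Weak-to-strong theorems are known for pure states [GKi], and for mixtures with a fixed decomposition into convergent rank-one terms [GKG]. Strong LAN has been proved case by case:

- for qubits [GKa, GJK];
- in finite dimensions, for simple spectrum and full rank [KG], and for fixed rank and simple nonzero spectrum [LN];
- for unitary orbits of arbitrary finite-dimensional states [YT];
- for pure states in infinite dimensions [BGN];
- for the complete output of a quantum Markov chain [GKi, GKG].

Fujiwara and Yamagata [FY] represent limit laws of measurements in general regular models, but do not give channels in both directions. Nussbaum and Szkoła [NS] treat time series that are already Gaussian.

### Results

For density operators $h_\theta$, define the *Hellinger transform*

$$\eta_E(\theta_1,s_1;\dots;\theta_m,s_m)=\operatorname{tr}\big(h_{\theta_1}^{s_1}\cdots h_{\theta_m}^{s_m}\big),\qquad s_j>0,\quad \sum_j s_j=1.$$

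Repetitions among the $\theta_j$ are allowed. On a general algebra, $h_\theta$ is the density of $\varphi_\theta$ in Haagerup's space $L^1(M)$. We say $E_n\to E$ *weakly* if $\eta_{E_n}\to\eta_E$ pointwise.

Call $E$ *amenable* if its minimal sufficient algebra (§2) is injective. Every family of density operators on a Hilbert space is amenable.

**Theorem A.** *Let $\Theta$ be finite.*

1. *$E\sim F$ if and only if $\eta_E=\eta_F$. Every sequence of experiments has a weakly convergent subsequence. For faithful states, weak convergence coincides with that of Guţă and Jenčová.*
2. *Strong convergence implies weak convergence.*
3. *Weak convergence to an amenable experiment implies strong convergence.*
4. *A strong limit of amenable experiments is amenable. Thus families of density operators converge strongly to $E$ if and only if they converge weakly to $E$ and $E$ is amenable.*
5. *Some sequence of pairs of invertible density matrices converges weakly but has no strongly convergent subsequence.*

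To state the applications, let $\mathfrak h$ be a Hilbert space, with inner product linear on the right. On its symmetric Fock space put $\Phi(f)=a^*(f)+a(f)$ and $W(f)=e^{i\Phi(f)}$, so that

$$W(f)W(g)=e^{-i\operatorname{Im}\langle f,g\rangle}W(f+g).$$

For a real subspace $L$, let $R(L)=\{W(f):f\in L\}''$. A *Gaussian shift* with means $m_\theta$ is a family of normal states on $R(L)$ with

$$\Gamma_\theta(W(f))=\exp\big(im_\theta(f)-\tfrac12\|f\|^2\big).$$

**Independent systems.** Let $\rho$ be any density operator on a separable Hilbert space $\mathcal H$, and let $Q$ project onto its kernel. A *tangent vector* is a self-adjoint Hilbert–Schmidt operator $\xi$ with $\operatorname{Tr}\rho^{1/2}\xi=0$ and $y:=Q\xi Q\ge0$.

Take $\mathfrak h$ to be the Hilbert–Schmidt class, and let

$$L=\{A\rho^{1/2}:A=A^*\in B(\mathcal H),\ \operatorname{Tr}\rho A=0\}.$$

Let $\Gamma_\xi$ be the coherent state of amplitude $\xi$, restricted to $R(L)$. Its mean is $m_\xi(A\rho^{1/2})=\operatorname{Tr}A(\xi\rho^{1/2}+\rho^{1/2}\xi)$. Let

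$$\Pi_\xi=e^{-\operatorname{Tr}y^2}\bigoplus_{k\ge0}\frac{(y^2)^{\otimes k}}{k!}$$

be the Poisson state of intensity $y^2$ (see [Ts]).

**Theorem B.** *Let $(\xi_\theta)_{\theta\in\Theta}$ be a family of tangent vectors that is relatively compact in Hilbert–Schmidt norm. Suppose that density operators $\rho_{n,\theta}$ satisfy*

$$\sup_\theta\big\|\sqrt n\,(\rho_{n,\theta}^{1/2}-\rho^{1/2})-\xi_\theta\big\|_2\to0.$$

*Then $(\rho_{n,\theta}^{\otimes n})_{\theta\in\Theta}$ converges strongly to $(\Gamma_{\xi_\theta}\otimes\Pi_{\xi_\theta})_{\theta\in\Theta}$.*

*In particular, suppose $\theta\mapsto\rho_\theta^{1/2}$ is differentiable in Hilbert–Schmidt norm at an interior point $\theta_0\in\mathbb R^r$. Then $(\rho_{\theta_0+u/\sqrt n}^{\otimes n})_{|u|\le R}$ converges strongly to a Gaussian shift, for every $R$.*

The last hypothesis is the quantum form of Le Cam's differentiability in quadratic mean.

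**Gibbs states.** Consider finite-dimensional spins on $\mathbb Z^D$. Let $J(\theta)$ be a Hermitian observable on a fixed finite set of sites, linear in $\theta\in\mathbb R^r$, with translates $J_x(\theta)$. Let $H_n(\theta)$ be the sum of the translates lying in $\Lambda_n=\{-n,\dots,n\}^D$. Let $\omega_{n,\theta}$ have density proportional to $e^{-H_n(\theta)}$; the inverse temperature is absorbed in $\theta$. Write $\omega(A;B)=\omega(AB)-\omega(A)\omega(B)$. We use two hypotheses.

**(U)** The infinite-volume dynamics $\alpha_t$ at $\theta_0$ has a unique KMS state $\omega$ at inverse temperature 1.

**(C)** There are $b\ge0$ and a function $g$, decaying faster than every power, such that

$$|\omega_{n,\theta}(A;B)|\le\|A\|\,\|B\|\,(|X|+|Y|)^b\,g(\ell).$$

This is required for all $n$, all $\theta$ near $\theta_0$, and all $A,B$ whose supports $X,Y$ lie on opposite sides of a coordinate slab of width $\ell$.

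**Theorem C.** *Under (U) and (C), the experiments $(\omega_{n,\,\theta_0+u/\sqrt{|\Lambda_n|}})_{|u|\le R}$ converge strongly to a Gaussian shift, for every $R$. Put*

$$c_{uv}(t)=\sum_{x\in\mathbb Z^D}\omega\big(J_0(u);\alpha_{-t}(J_x(v))\big).$$

*This function extends analytically to the strip $-1<\operatorname{Im}t<0$. The space $L$ of the limit is the real span of vectors $f_{v,t}$, with*

$$\langle f_{u,s},f_{v,t}\rangle=c_{uv}(t-s),\qquad m_u(f_{v,t})=\int_0^1c_{vu}(-t-i\tau)\,d\tau.\tag{1}$$

*The hypotheses hold for every $\theta_0$ if $D=1$, and for all sufficiently small $\theta_0$ in every dimension.*

The last sentence uses known results. For (U), see [BR, §6.2.5]. For (C), see [KK, Theorem 1] on chains and [K+, Theorem 2] at high temperature.

Two further consequences are proved in §7. The first is a stable form of the no-broadcasting theorem [B+].

**Corollary D.** *For all $k$ and $\varepsilon>0$ there are $\delta>0$ and $d$, independent of the Hilbert space, with the following property. Suppose one channel maps each of $k$ density operators to a bipartite state whose two marginals are $\delta$-close to the input in trace norm. Then the family is within Le Cam distance $\varepsilon$ of a classical experiment on $d$ points.*

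Call a class of $k$-tuples of density operators *uniformly compressible* if, for each $\varepsilon>0$, there is $d$ such that every member is within Le Cam distance $\varepsilon$ of an experiment on $M_d$. Incompressible classes were recently constructed in [W+, SZ].

**Corollary E.** *A class is uniformly compressible if and only if all weak limits of its sequences are amenable.*

Our proofs use compactness and give no rates. They do not replace the quantitative estimates of [GJK, KG, LN, YT] in the cases treated there.

## 2. Standard tools

Until §5, $\Theta$ is finite. Write $e_\theta$ for the support of $\varphi_\theta$, and $\bar\varphi$ for the average of the states. Compressing to the support of $\bar\varphi$ changes neither the equivalence class nor the Hellinger transform.

**(F1) Noncommutative $L^p$ spaces** [AM, Lemma A; JX, §§1–2]. Powers $h^z$ are taken on the support of $h$. For densities of states $h_j$ and $x_j\in M$, the function

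$$z\mapsto\operatorname{tr}(h_1^{z_1}x_1\cdots h_m^{z_m}x_m)$$

is continuous on $\{\operatorname{Re}z_j\ge0,\ \sum z_j=1\}$, holomorphic in the interior, and bounded by $\prod\|x_j\|$. Products $h_1^{it_1}\cdots h_m^{it_m}$ with $\sum t_j=0$ lie in $M$.

A faithful normal conditional expectation $P:M\to N$ induces inclusions $L^p(N)\subset L^p(M)$. They send $h_\psi$ to $h_{\psi\circ P}$ and respect powers, products and $\operatorname{tr}$.

**(F2) Minimal sufficiency** [P, Ku]. Every experiment is equivalent to one, unique up to isomorphism, for which the identity is the only channel preserving all the states. Its algebra is the *minimal sufficient algebra*, and $\bar\varphi$ is faithful on it. If $\bar\varphi$ is faithful on $M$, this algebra is the range of a normal conditional expectation of $M$ preserving every $\varphi_\theta$.

**(F3) Injectivity** [C; BO, §§3.8, 9.3]. An algebra $M$ is injective if and only if its identity map is a pointwise ultraweak limit of compositions of channels $M\to M_d\to M$. Type I algebras are injective. So are tensor products of injective algebras, and algebras generated by directed families of them.

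By the Stone–von Neumann theorem, $R(L)$ is of type I for finite-dimensional $L$. Hence every $R(L)$ is injective.

**(F4) Ultraproducts** [R, §§1, 3, 5]. Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. The Banach ultraproduct $\prod_{\mathcal U}(M_n)_*$ is the predual of a von Neumann algebra $\mathcal M$. The C\*-ultraproduct $\mathcal A=\prod_{\mathcal U}M_n$ is ultraweakly dense in $\mathcal M$, with the termwise pairing.

Moreover, $L^p(\mathcal M)=\prod_{\mathcal U}L^p(M_n)$ for $1\le p<\infty$. Products, $\operatorname{tr}$, and positive powers of positive elements are computed termwise. Raynaud states this for ultrapowers; our algebra is a central summand of the ultrapower of $\bigoplus_nM_n$.

A sequence $E_n$ therefore defines an experiment $E_{\mathcal U}=(\mathcal M,(\varphi_{n,\theta})_{\mathcal U})$, and

$$\eta_{E_{\mathcal U}}=\lim_{\mathcal U}\eta_{E_n}.\tag{2}$$

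The preadjoints of a sequence of channels induce a normal map between the ultraproducts. It acts termwise on the C\*-ultraproduct, so it is ucp by Kaplansky density. Consequently,

$$\Delta(E_{\mathcal U},F_{\mathcal U})\le\lim_{\mathcal U}\Delta(E_n,F_n),\tag{3}$$

and $E_{\mathcal U}\sim F_{\mathcal U}$ when the right side is zero.

## 3. The Hellinger transform

**Proposition 1.** *$E\sim F$ if and only if $\eta_E=\eta_F$.*

*Proof.* By (F1) and (F2), an experiment has the same transform as its minimal sufficient version. This proves necessity.

For sufficiency, assume that $\bar\varphi$ is faithful. Let $N\subset M$ be the ultraweakly closed span of the words

$$w=h_{\theta_1}^{it_1}\cdots h_{\theta_m}^{it_m},\qquad\sum_j t_j=0.$$

The words are closed under products and adjoints, and include every $e_\theta$. So $N$ is a von Neumann algebra containing $\bigvee e_\theta=1$.

By analytic continuation and (F1), $\eta_E$ determines all the numbers $\varphi_\theta(w)=\operatorname{tr}(h_\theta w)$. Through the GNS representation of the faithful state $\bar\varphi$, these determine $(N,\varphi_\theta|_N)$ up to isomorphism. It remains to find a channel $M\to N$ preserving all the states.

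Put $k=|\Theta|$ and $e=\operatorname{diag}(e_\theta)$. Let $\tilde M=eM_k(M)e$ and $\tilde N=eM_k(N)e$. The functional $\tilde\varphi(X)=\sum_\theta\varphi_\theta(X_{\theta\theta})$ is faithful on $\tilde M$. Its modular group acts by

$$X_{\theta\theta'}\mapsto h_\theta^{it}X_{\theta\theta'}h_{\theta'}^{-it},$$

and so preserves $\tilde N$. Takesaki's theorem [Ta, IX.4.2] gives a $\tilde\varphi$-preserving normal conditional expectation $\tilde P:\tilde M\to\tilde N$.

Let $v\in M_{1,k}(N)$ be the polar part of the row $(e_\theta)_\theta$. Then $vv^*=1$ and $v=ve$, so

$$P(x)=v\,\tilde P(v^*xv)\,v^*$$

is a channel from $M$ to $N$. Let $r_\theta$ be the row with $e_\theta$ in position $\theta$ and zeros elsewhere. Since $r_\theta^*v\in\tilde N$, the bimodule property gives

$$r_\theta^*P(x)r_\theta=\tilde P(r_\theta^*xr_\theta).$$

Applying $\tilde\varphi$ yields $\varphi_\theta(P(x))=\varphi_\theta(x)$. ∎

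For faithful states, fix a base point $0\in\Theta$. Convergence in the sense of [GJ] means that $\varphi_{n,0}(w_n)\to\varphi_0(w)$ for each product $w$ of cocycles $h_\theta^{it}h_0^{-it}$ and their adjoints. Here $w_n$ is the corresponding product in $E_n$.

**Proposition 2.** *If all states of $E_n$ and $E$ are faithful, this is equivalent to weak convergence.*

*Proof.* Assume that the cocycle moments converge. Fix $(\theta_j,s_j)$ and put

$$G(z)=\operatorname{tr}\big(h_0^{1-z}h_{\theta_1}^{s_1z}\cdots h_{\theta_m}^{s_mz}\big),\qquad0\le\operatorname{Re}z\le1.$$

Define $G_n$ and $G_{\mathcal U}$ likewise. We have $|G_n-G|\le2$ on the strip, and $G_n\to G$ on the imaginary axis. The subharmonic function $\log|G_n-G|$ is at most the Poisson integral of its boundary values. By Fatou's lemma, $G_n\to G$ inside the strip.

By (2) and continuity, $G_{\mathcal U}=G$ on $[0,1]$. Taking $m=1$ and $z=1$ gives $\operatorname{tr}(e_0h_\theta)=1$ in $E_{\mathcal U}$. Thus $e_\theta\le e_0$ there, and the identity $G_{\mathcal U}(1)=G(1)$ says $\eta_{E_{\mathcal U}}=\eta_E$. Since $\mathcal U$ is arbitrary, $E_n\to E$ weakly.

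Conversely, assume weak convergence. By Vitali's theorem, the transforms also converge at complex exponents with positive real parts.

Call $h_{\theta_1}^{z_1}\cdots h_{\theta_m}^{z_m}$ an *interior word* if $\operatorname{Re}z_j>0$ and $\sum z_j=\frac12$. It defines vectors $\chi\in L^2(M)$ and $\chi_n\in L^2(M_n)$. Inner products of interior words converge.

Call a system of vectors $(\zeta,(\zeta_n))$ *approximable* if, for every $\varepsilon>0$, some interior word satisfies $\|\zeta-\chi\|<\varepsilon$ and $\limsup\|\zeta_n-\chi_n\|<\varepsilon$. Inner products of approximable systems also converge.

The unitaries $\zeta\mapsto h_\theta^{it}\zeta h_0^{-it}$ preserve approximability. Indeed, replace $\chi$ by

$$\chi^{(a)}=h_\theta^{a}\,h_{\theta_1}^{(1-4a)z_1}\cdots h_{\theta_m}^{(1-4a)z_m}\,h_0^{a}.$$

By (F1) and faithfulness, $\lim_n\|\chi_n^{(a)}-\chi_n\|=\|\chi^{(a)}-\chi\|$ tends to zero as $a\downarrow0$. The unitary sends $\chi^{(a)}$ to another interior word.

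Each $wh_0^{1/2}$ is obtained from $h_0^{1/2}$ by finitely many such unitaries. Hence $\varphi_{n,0}(w_n)\to\varphi_0(w)$. ∎

## 4. Proof of Theorem A

**Lemma 3.** *An experiment is amenable if and only if it is a strong limit of experiments on matrix algebras. Every experiment on an injective algebra is amenable.*

*Proof.* Let $M$ be injective. The channels $M\to M$ that factor through matrix algebras form a convex set, by a block-diagonal construction. By (F3), the tuple $(\varphi_\theta)$ lies in the weak closure of the corresponding tuples $(\varphi_\theta\circ T)$. By Mazur's theorem it lies in their norm closure.

We therefore find channels $a:M\to M_d$ and $b:M_d\to M$ with $\|\varphi_\theta\circ b\circ a-\varphi_\theta\|<\varepsilon$ for all $\theta$. Then $\Delta(E,(M_d,\varphi_\theta\circ b))<\varepsilon$.

Conversely, let $E$ be minimal sufficient and a strong limit of matrix experiments. There are channels $T_j$ factoring through matrix algebras with $\varphi_\theta\circ T_j\to\varphi_\theta$. Any pointwise ultraweak cluster point $T$ is ucp and preserves all the states. It is normal, because it preserves the faithful normal state $\bar\varphi$. By minimality $T=\mathrm{id}$, and (F3) gives injectivity. ∎

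The next lemma brings channels back from the ultraproduct. Its first half is the usual lifting argument for matrix algebras, as in Choi and Effros [CE].

**Lemma 4.** *If $F=(M_d,\psi_\theta)$, then $\lim_{\mathcal U}\Delta(E_n,F)\le\Delta(E_{\mathcal U},F)$.*

*Proof.* First let $T:M_d\to\mathcal M$ be a channel. The square root of its Choi matrix gives a column $B\in M_{d^2,1}(\mathcal M)$ with

$$T(x)=B^*(x\otimes1_d)B,\qquad B^*B=1.$$

By Kaplansky density, approximate $B$ strongly by a contraction $B'$ with entries in $\mathcal A$. Represent $B'$ by contractions $B_n$, and define channels

$$T_n(x)=B_n^*(x\otimes1_d)B_n+x_{11}(1-B_n^*B_n).$$

The functionals $\lim_{\mathcal U}\varphi_{n,\theta}\circ T_n$ approach $\varphi_{\mathcal U,\theta}\circ T$ as $B'\to B$. All these limits hold in norm, because $M_d$ is finite-dimensional. Thus $\lim_{\mathcal U}\delta(E_n,F)\le\delta(E_{\mathcal U},F)$.

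Next let $S:\mathcal M\to M_d$ be a channel. Normal completely positive maps into $M_d$ correspond to positive normal functionals on $M_d(\mathcal M)$, through

$$\hat S([x_{ij}])=\sum_{i,j}S(x_{ij})_{ij}.$$

Represent $\hat S$ by self-adjoint normal functionals $\hat S_n$ on $M_d(M_n)$. If $p_n$ is the support of the negative part of $\hat S_n$, then

$$\lim_{\mathcal U}\|\hat S_n^-\|=-\hat S((p_n)_{\mathcal U})\le0.$$

We may therefore replace $\hat S_n$ by its positive part. This gives normal completely positive maps $S_n:M_n\to M_d$ representing $S$, with $S_n(1)\to1$ along $\mathcal U$.

For $\mathcal U$-almost all $n$, conjugation by $S_n(1)^{-1/2}$ makes $S_n$ a channel, and these channels still represent $S$. Then

$$\lim_{\mathcal U}\|\psi_\theta\circ S_n-\varphi_{n,\theta}\|=\|\psi_\theta\circ S-\varphi_{\mathcal U,\theta}\|.$$

This proves the inequality for the other deficiency. ∎

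**Part 1.** Propositions 1 and 2 prove everything except compactness. By (F1), Montel's theorem and a diagonal argument, the transforms converge along a subsequence. By (2), their limit is the transform of an experiment.

**Part 2.** If $\Delta(E_n,E)\to0$, then $E_{\mathcal U}$ is equivalent to the ultrapower of $E$. Proposition 1 and (2) give $\lim_{\mathcal U}\eta_{E_n}=\eta_E$ for every $\mathcal U$.

**Part 3.** By Proposition 1 and (2), $E_{\mathcal U}\sim E$. By Lemma 3, choose a matrix experiment $F$ with $\Delta(E,F)<\varepsilon$. Lemma 4 gives

$$\lim_{\mathcal U}\Delta(E_n,E)\le\Delta(E_{\mathcal U},F)+\Delta(F,E)<2\varepsilon.$$

Both $\varepsilon$ and $\mathcal U$ are arbitrary.

**Part 4.** This follows from Lemma 3 and parts 2 and 3.

**Part 5.** The recent incompressibility theorem [SZ], combined with part 1, would suffice. We give a short explicit example instead.

Let $G=\mathrm{PSL}_2(\mathbb Z)=\mathbb Z_2*\mathbb Z_3$, with generators $a,b$ of orders 2 and 3. The element $g=a+b-b^{-1}$ generates the group von Neumann algebra $L(G)$. Indeed, its real part is $a$, and its imaginary part separates the three eigenspaces of $b$.

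On $M=M_3\otimes L(G)$ put

$$Y=\operatorname{diag}(0,1,3)\otimes1,\qquad X=e_{12}\otimes1+e_{23}\otimes1+e_{13}\otimes g+\text{adjoint}.$$

Let $E$ consist of the two states whose densities with respect to the trace are proportional to $e^Y$ and $e^{Y+X}$.

By (F1) and (F2), the minimal sufficient algebra contains $w_t=e^{it(Y+X)}e^{-itY}$. It therefore contains $-iw_t^*\dot w_t=e^{itY}Xe^{-itY}$. The frequencies $\pm1,\pm2,\pm3$ are distinct, so it contains $e_{12}\otimes1$, $e_{23}\otimes1$ and $e_{13}\otimes g$. Hence it equals $M$, which is not injective because $G$ is not amenable.

Define $E_p$ by the same formulas in the regular representation of $\mathrm{PSL}_2(\mathbb Z/p)$, for primes $p$. Each nontrivial element of $G$ is nontrivial modulo all large $p$. So normalized traces of polynomials in $X,Y$ converge. Expanding the exponentials in their uniformly convergent power series shows that $E_p\to E$ weakly. By parts 1, 2 and 4, no subsequence has a strong limit. ∎

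## 5. Proof of Theorem B

**Reduction to finitely many matrix entries.** Vector states with overlap of modulus $a$ are at norm distance at most $2\sqrt{1-a^2}$. Apply this to square roots of densities and to coherent vectors, using $\operatorname{Tr}\Pi_\xi^{1/2}\Pi_{\xi'}^{1/2}=e^{-\|y-y'\|_2^2/2}$. We obtain

$$\|\sigma^{\otimes n}-\sigma'^{\otimes n}\|_1\le2\sqrt n\,\|\sigma^{1/2}-\sigma'^{1/2}\|_2,\qquad
\|\Gamma_\xi\otimes\Pi_\xi-\Gamma_{\xi'}\otimes\Pi_{\xi'}\|\le4\|\xi-\xi'\|_2.\tag{4}$$

Choose an orthonormal eigenbasis $|j\rangle$ of $\rho$, with eigenvalues $p_j\ge0$. Let $P_d$ project onto the first $d$ vectors. Every tangent vector $\xi$ is a limit of tangent vectors $P_d\xi P_d-\gamma_dP_d\rho^{1/2}$, with scalars $\gamma_d\to0$.

By compactness and (4), it suffices to treat finitely many tangent vectors supported in one $P_d$. We may also choose any convenient states with the prescribed first-order expansions. The limit lives on an injective algebra, so by Theorem A we need only prove weak convergence.

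Write

$$\xi=x+y+[K,\rho^{1/2}].$$

Here $x$ consists of the entries with $p_j=p_k>0$, and $y=Q\xi Q$. The anti-Hermitian matrix $K$ has entries $K_{kj}=\xi_{kj}/(\sqrt{p_j}-\sqrt{p_k})$ when $p_j\ne p_k$, and zero entries otherwise. With $\epsilon=n^{-1/2}$, choose

$$\sigma_\epsilon(\xi)=\frac{e^{\epsilon K}\big((\rho^{1/2}+\epsilon x)^2+\epsilon^2y^2\big)e^{-\epsilon K}}{1+\epsilon^2(\|x\|_2^2+\|y\|_2^2)}.$$

For small $\epsilon$ we have $\rho^{1/2}+\epsilon x\ge0$, and $\sigma_\epsilon(\xi)^{1/2}=\rho^{1/2}+\epsilon\xi+O(\epsilon^2)$.

**One copy.** Fix $(\xi_i,s_i)_{i\le m}$. We claim that

$$\operatorname{Tr}\prod_i\sigma_\epsilon(\xi_i)^{s_i}=1+\epsilon^2(c_1+c_2+c_3)+o(\epsilon^2),\tag{5}$$

where

$$c_1=2\Big\|\sum_i s_ix_i\Big\|_2^2-2\sum_i s_i\|x_i\|_2^2,\qquad
c_2=\operatorname{Tr}\prod_i y_i^{2s_i}-\sum_i s_i\|y_i\|_2^2,$$

and $c_3$ is the coefficient of $\epsilon^2$ in

$$\operatorname{Tr}\prod_ie^{\epsilon K_i}\rho^{s_i}e^{-\epsilon K_i}.\tag{6}$$

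Up to conjugation and normalization, the $i$th factor in (5) is the orthogonal sum $(\rho^{1/2}+\epsilon x_i)^{2s_i}+\epsilon^{2s_i}y_i^{2s_i}$. Multiply out.

- The term using only the $y_i$ is $\epsilon^2\operatorname{Tr}\prod y_i^{2s_i}+O(\epsilon^3)$.
- A mixed term passes between $Q$ and $1-Q$ at least twice around the trace, and each passage is $O(\epsilon)$. It also contains a finite-rank factor $\epsilon^{2s_i}y_i^{2s_i}$. It is therefore $o(\epsilon^2)$.
- In the remaining term, contributions with exactly one $K_i$ vanish. Indeed, all other factors commute with $\rho$, and $K_i$ has zero diagonal blocks. The contributions with two $K$'s give $\epsilon^2c_3+O(\epsilon^3)$.

For the contributions without any $K_i$, use the following expansion on each eigenspace with eigenvalue $p>0$:

$$(\sqrt p+\epsilon x)^{2s}=p^s\big(1+2s\epsilon x/\sqrt p+s(2s-1)\epsilon^2x^2/p+O(\epsilon^3)\big).$$

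Since $\operatorname{Tr}\rho^{1/2}x_i=0$, these contributions sum to

$$1+\epsilon^2\Big(2\Big\|\sum_i s_ix_i\Big\|_2^2-\sum_i s_i\|x_i\|_2^2\Big)+O(\epsilon^3).$$

Including the normalizations proves (5).

The transform is multiplicative under tensor products. Hence the transforms of the $n$-copy experiments converge to $e^{c_1+c_2+c_3}$.

**The limit.** The Poisson family has transform $e^{c_2}$, by summing the exponential series.

For the Gaussian family, split $L$ into the following subspaces, which are mutually orthogonal for the complex inner product.

- The self-adjoint operators supported in $P_d(1-Q)$ that commute with $\rho$ and are orthogonal to $\rho^{1/2}$.
- For each $j,k\le d$ with $p_j>p_k$, the vectors $A\rho^{1/2}$ with $A=z|j\rangle\langle k|+\bar z|k\rangle\langle j|$.
- The vectors $A\rho^{1/2}\in L$ with $P_dAP_d\in\mathbb RP_d+QB(\mathcal H)Q$.

The experiment is the corresponding tensor product. The means vanish on the last subspace, so that factor does not depend on $\xi$.

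On the first subspace the fields commute. We get the classical Gaussian family $N(2x,I)$, whose transform is $e^{c_1}$.

For a pair $p_j>p_k$, put $q=p_k/p_j$. Extend $A\mapsto\Phi(A\rho^{1/2})$ complex-linearly, and let $a$ be the image of $|j\rangle\langle k|/\sqrt{p_j-p_k}$. Then $[a,a^*]=1$. At $\xi=0$ this oscillator is in the thermal state $\phi=(1-q)q^{a^*a}$, which is the vacuum if $q=0$. The state $\Gamma_\xi$ is $e^{\hat K}\phi e^{-\hat K}$, where

$$\hat K=\sqrt{p_j-p_k}\,\big(K_{kj}a^*-\overline{K_{kj}}\,a\big).$$

Summing geometric series gives, for $0\le t\le1$,

$$\operatorname{Tr}(\phi^{1-t}\hat K\phi^t\hat K')=-p_j\big(q^t\,\overline{K_{kj}}K'_{kj}+q^{1-t}K_{kj}\overline{K'_{kj}}\big).$$

In this computation zeroth powers mean the identity. The sum of the right side over all pairs is exactly $\operatorname{Tr}(\rho^{1-t}K\rho^tK')$.

The coefficient $c_3$ is a linear combination of the numbers $\operatorname{Tr}(\rho^{1-t}K_i\rho^tK_l)$. The analogue of (6) for the product of the oscillators has the same formal expansion, and hence the same second-order coefficient. By Wick's formula, that analogue is the exponential of a constant times $\epsilon^2$. It therefore equals $e^{c_3\epsilon^2}$.

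Setting $\epsilon=1$ shows that the limit has transform $e^{c_1+c_2+c_3}$, as required.

For the last assertion of the theorem, let $\xi_u$ be the derivative of $\rho_\theta^{1/2}$ in direction $u$. Normalization and positivity make both $\xi_u$ and $\xi_{-u}=-\xi_u$ tangent vectors. Thus $Q\xi_uQ=0$, and the Poisson factor is trivial. ∎

## 6. Proof of Theorem C

We first show that a central limit theorem for time-evolved observables implies strong LAN.

Let $\rho_n$ be invertible density matrices. Let $V_n(u)$ be Hermitian and linear in $u\in\mathbb R^r$, with $\operatorname{Tr}\rho_nV_n(u)=0$. Put

$$\rho_{n,u}=Z_n(u)^{-1}e^{\log\rho_n+V_n(u)},\qquad V_n(u,t)=\rho_n^{it}V_n(u)\rho_n^{-it}.$$

Cumulants are defined by the usual sum over set partitions, keeping the order of the operators within each block.

**Proposition 5.** *Assume the following.*

(i) *$\operatorname{Tr}\rho_nV_n(u)V_n(v,t)$ converges to a continuous function $c_{uv}(t)$. All cumulants of order at least 3 of the $V_n(u_j,t_j)$ in $\rho_n$ tend to zero, locally uniformly in the times.*

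(ii) *For every $R$, the numbers $\operatorname{Tr}\rho_{n,u}V_n(v)^2$ are bounded uniformly in $n$, $|u|\le R$ and $|v|\le1$.*

*Then $(\rho_{n,u})_{|u|\le R}$ converges strongly to the Gaussian shift (1).*

*Proof.* **Step 1: the limiting modular group.** Write $\operatorname{Tr}\rho_nV_n(u)V_n(v,t)=\int e^{it\lambda}\,d\nu_{n,uv}(\lambda)$. In an eigenbasis of $\rho_n$,

$$\nu_{n,uv}=\sum_{j,k}p_j\,V_n(u)_{jk}V_n(v)_{kj}\,\delta_{\log(p_k/p_j)}.$$

Thus $e^\lambda\nu_{n,uv}$ is the reflection of $\nu_{n,vu}$. By Lévy's continuity theorem and polarization, these measures converge weakly, and the reflection identity persists. So $c_{uv}$ extends to a bounded continuous function on $-1\le\operatorname{Im}t\le0$, holomorphic inside, with

$$c_{uv}(t-i)=c_{vu}(-t).\tag{7}$$

The kernel in (1) is positive semidefinite, being a limit of such kernels. It defines $\mathfrak h$ and $L$. Let $\Gamma_0$ be the vacuum state on $R(L)$, and let $\sigma_t$ be induced by $f_{u,s}\mapsto f_{u,s+t}$. We have

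$$\Gamma_0(W(f)W(g))=\Gamma_0(W(f))\,\Gamma_0(W(g))\,e^{-\langle f,g\rangle}.\tag{8}$$

Equations (7) and (8) give the modular KMS condition on the Weyl operators. The vacuum is cyclic, since $L+iL$ is dense. Hence $\Gamma_0$ is faithful, with modular group $\sigma$ [BR, §5.3.1].

**Step 2: unnormalized cocycles.** Put $w_{n,t}(u)=e^{it(\log\rho_n+V_n(u))}\rho_n^{-it}$. Then

$$\partial_tw_{n,t}(u)=i\,w_{n,t}(u)V_n(u,t).$$

Any fixed product of these unitaries and their adjoints is therefore the endpoint $U_n(T)$ of a solution of

$$U_n'(s)=iU_n(s)X_n(s),\qquad U_n(0)=1,\qquad X_n(s)=V_n(u(s),t(s)).$$

Here $u(s)$ is piecewise constant and $t(s)$ is piecewise linear, both independent of $n$. Products correspond to concatenating paths. Adjoints correspond to reversing the path and changing the sign of $u$.

Put $f(s)=f_{u(s),t(s)}$. The remainder of order $k$ in the Dyson expansion of $U_n(T)$ is

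$$i^k\int_{0<s_1<\dots<s_k<T}U_n(s_1)X_n(s_1)\cdots X_n(s_k)\,ds.$$

By (i), moments converge boundedly to their Wick sums. By Cauchy–Schwarz, the modulus of the expectation of this remainder has limit superior at most

$$\frac{T^k}{k!}\sqrt{(2k-1)!!}\ \max_s\|f(s)\|^k.$$

This tends to zero as $k\to\infty$. Summing the Wick expansions gives

$$\operatorname{Tr}\rho_nU_n(T)\longrightarrow\exp\Big(-\iint_{s<s'}\langle f(s),f(s')\rangle\,ds\,ds'\Big)=\Gamma_0(w[f]),\tag{9}$$

where

$$w[f]=\exp\Big(-i\iint_{s<s'}\operatorname{Im}\langle f(s),f(s')\rangle\,ds\,ds'\Big)\,W\Big(\int_0^Tf(s)\,ds\Big).$$

By the Weyl relations, $w[\cdot]$ also turns concatenation into products, and reversal with a sign change into adjoints. Let $w_t(u)$ be its value on the path defining $w_{n,t}(u)$. Then $w_t(u)$ is a strongly continuous unitary $\sigma$-cocycle.

By Connes' converse theorem [Ta, VIII.3.8], there is a faithful normal semifinite weight $\psi_u$ with $[D\psi_u:D\Gamma_0]_t=w_t(u)$.

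**Step 3: normalization.** Fix $u$. Let $\mu$ be the vacuum spectral measure of the logarithm of the relative modular operator of $\psi_u$ and $\Gamma_0$. Its characteristic function is $\Gamma_0(w_t(u))$, and $\psi_u(1)=\int e^\lambda d\mu$.

Let $\mu_n$ be the corresponding measure with characteristic function $\operatorname{Tr}\rho_nw_{n,t}(u)$. By (9), $\mu_n\to\mu$ weakly. Diagonalizing $\log\rho_n$ and $\log\rho_n+V_n(u)$ gives

$$\int e^\lambda d\mu_n=Z_n(u),\qquad\int\lambda^2e^\lambda d\mu_n=Z_n(u)\operatorname{Tr}\rho_{n,u}V_n(u)^2.$$

Convexity of $s\mapsto\log Z_n(su)$ gives $\log Z_n(u)\le\operatorname{Tr}\rho_{n,u}V_n(u)$. By (ii), both integrals are bounded. Hence $e^\lambda$ is uniformly integrable, and

$$Z_n(u)\to\psi_u(1)\in(0,\infty).$$

Put $\Gamma_u=\psi_u/\psi_u(1)$. The normalized cocycles are $Z_n(u)^{-it}w_{n,t}(u)$ and $\psi_u(1)^{-it}w_t(u)$. By (9), their joint moments converge. Proposition 2 and Theorem A now give strong convergence to $(\Gamma_u)$ on every finite parameter set.

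**Step 4: identification.** For $f\in L$, equation (8) gives

$$\Gamma_0(W(f)w_t(u))=\Gamma_0(W(f))\,\Gamma_0(w_t(u))\exp\Big(-\int_0^t\langle f,f_{u,s}\rangle\,ds\Big).$$

Continue both sides to $t=-i$, using (F1) and Step 1. The left side becomes $\psi_u(W(f))$, and the right side becomes $e^{-\|f\|^2/2}\,\psi_u(1)\,e^{im_u(f)}$. Thus $(\Gamma_u)$ is the Gaussian shift (1).

**Step 5: uniformity.** The two relative entropies between $\rho_{n,u}$ and $\rho_{n,v}$ sum to $\operatorname{Tr}(\rho_{n,u}-\rho_{n,v})V_n(u-v)$. Pinsker's inequality and (ii) give

$$\|\rho_{n,u}-\rho_{n,v}\|_1^2\le C_R|u-v|\qquad(|u|,|v|\le R).$$

The limit inherits this bound from strong convergence on finite sets. A finite net in the ball now gives strong convergence on the whole ball. ∎

**Verification for Gibbs states.** Let $N=|\Lambda_n|$, let $\rho_n$ be the density of $\omega_{n,\theta_0}$, and put

$$V_n(u)=-N^{-1/2}\big(H_n(u)-\operatorname{Tr}\rho_nH_n(u)\big).$$

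Then $\rho_{n,u}$ is the density of $\omega_{n,\theta_0+u/\sqrt N}$.

By (C), the variance of $V_n(v)$ in $\rho_{n,u}$ is bounded uniformly for bounded $u,v$. The derivative of $s\mapsto\operatorname{Tr}\rho_{n,su}V_n(v)$ is the Kubo–Mori covariance of $V_n(u)$ and $V_n(v)$. Its modulus is at most the product of their standard deviations. The mean vanishes at $s=0$, so it is bounded too. This proves (ii).

Condition (i) is a fluctuation central limit theorem of the kind studied by Goderis, Verbeure and Vets [GVV]. Consider the cumulant of $m\ge2$ operators

$$\rho_n^{it_j}J_{x_j}(u_j)\rho_n^{-it_j},$$

with bounded times. Let $\ell$ be the $\ell^\infty$-diameter of $\{x_1,\dots,x_m\}$. In some coordinate, the points split into two nonempty groups with a gap of at least $\ell/m$.

By the Lieb–Robinson bound [BR, §6.2.1], each operator can be replaced by one supported within distance $\ell/(4m)$ of $x_j$. The error is exponentially small in $\ell$, uniformly in $n$. The two groups then commute. By (C), every moment of these operators factorizes between the groups, up to $O(\ell^{-k})$ for every $k$.

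A cumulant is a polynomial in moments, and it vanishes under exact factorization. Our cumulant is therefore $O((1+\ell)^{-k})$ for every $k$. Summing over positions shows that cumulants of order $m$ of the $V_n(u_j,t_j)$ are $O(N^{1-m/2})$.

It remains to treat $m=2$. Limits of Gibbs states along boxes exhausting $\mathbb Z^D$ are KMS states [BR, §6.2.2]. By (U), the state seen from a site $x$ converges to $\omega$ as the distance from $x$ to the boundary tends to infinity. The finite-volume dynamics likewise converges to $\alpha$. The summable bound just proved permits dominated convergence. It gives the series for $c_{uv}$ in Theorem C, and its continuity.

Proposition 5 now proves Theorem C. ∎

## 7. Proofs of the corollaries

**Corollary D.** Suppose it fails for some $k$ and $\varepsilon$. Then there are experiments $E_n$, broadcastable with error $1/n$, at distance at least $\varepsilon$ from every classical experiment on $n$ points. Pass to a weakly convergent subsequence, whose limit is $E_{\mathcal U}$.

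Let $B_n$ be the broadcasting channels in the Heisenberg picture. Their two marginals induce channels $S,T$ on $\mathcal M$ that preserve all the states exactly. For $0\le x,y\le1$ in $\mathcal A$, the element $z=(B_n(x_n\otimes y_n))_{\mathcal U}$ satisfies

$$0\le z\le S(x),\qquad z\le T(y),\qquad S(x)+T(y)-z\le1.$$

By Kaplansky density and ultraweak compactness, such a $z\in\mathcal M$ exists for all $0\le x,y\le1$ in $\mathcal M$.

Let $N$ be the minimal sufficient algebra of $E_{\mathcal U}$, with equivalence channels $a:N\to\mathcal M$ and $b:\mathcal M\to N$. Minimality gives $bSa=bTa=\mathrm{id}$. So for any projections $p,q\in N$ there is $z\in N$ with

$$0\le z\le q,\qquad0\le p-z\le1-q.$$

Both $z$ and $p-z$ commute with $q$, and hence so does $p$. Thus $N$ is commutative.

By Theorem A, $E_n\to E_{\mathcal U}$ strongly. A commutative experiment is a strong limit of experiments on finite sets, by approximating its densities with simple functions. This contradicts the choice of $E_n$. ∎

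**Corollary E.** Suppose the class is uniformly compressible, and let $E_n\to E$ weakly with $E_n$ in the class. Choose experiments $F_n$ on one algebra $M_d$ with $\Delta(E_n,F_n)\le\varepsilon$. Their ultraproduct is again an experiment on $M_d$. By (3) and $E_{\mathcal U}\sim E$, it is within distance $\varepsilon$ of $E$. Lemma 3 shows that $E$ is amenable.

If the class is not uniformly compressible, choose $E_n$ in it at distance at least $\varepsilon$ from all experiments on the $n\times n$ matrices. Some subsequence converges weakly. If its limit were amenable, Theorem A and Lemma 3 would contradict this choice. ∎

## References

[AM] H. Araki, T. Masuda, Positive cones and $L_p$-spaces for von Neumann algebras, *Publ. RIMS* 18 (1982).

[B+] H. Barnum, C. Caves, C. Fuchs, R. Jozsa, B. Schumacher, Noncommuting mixed states cannot be broadcast, *Phys. Rev. Lett.* 76 (1996).

[BGN] C. Butucea, M. Guţă, M. Nussbaum, Local asymptotic equivalence of pure states ensembles and quantum Gaussian white noise, *Ann. Statist.* 46 (2018).

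[BO] N. Brown, N. Ozawa, C\*-Algebras and Finite-Dimensional Approximations, AMS, 2008.

[BR] O. Bratteli, D. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.

[C] A. Connes, Classification of injective factors, *Ann. of Math.* 104 (1976).

[CE] M.-D. Choi, E. Effros, The completely positive lifting problem for C\*-algebras, *Ann. of Math.* 104 (1976).

[FY] A. Fujiwara, K. Yamagata, Efficiency of estimators for locally asymptotically normal quantum statistical models, *Ann. Statist.* 51 (2023).

[GJ] M. Guţă, A. Jenčová, Local asymptotic normality in quantum statistics, *Commun. Math. Phys.* 276 (2007).

[GJK] M. Guţă, B. Janssens, J. Kahn, Optimal estimation of qubit states with continuous time measurements, *Commun. Math. Phys.* 277 (2008).

[GKa] M. Guţă, J. Kahn, Local asymptotic normality for qubit states, *Phys. Rev. A* 73 (2006).

[GKG] F. Girotti, J. Kiukas, M. Guţă, Asymptotic statistical theory of irreducible quantum Markov chains, arXiv:2603.20761.

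[GKi] M. Guţă, J. Kiukas, Equivalence classes and local asymptotic normality in system identification for quantum Markov chains, arXiv:1402.3535.

[GVV] D. Goderis, A. Verbeure, P. Vets, Dynamics of fluctuations for quantum lattice systems, *Commun. Math. Phys.* 128 (1990).

[J] B. Janssens, *Transformation & Uncertainty*, PhD thesis, Utrecht, 2010, arXiv:1011.3035.

[JX] M. Junge, Q. Xu, Noncommutative Burkholder/Rosenthal inequalities, *Ann. Probab.* 31 (2003).

[K+] M. Kliesch, C. Gogolin, M. Kastoryano, A. Riera, J. Eisert, Locality of temperature, *Phys. Rev. X* 4 (2014), 031019.

[KG] J. Kahn, M. Guţă, Local asymptotic normality for finite dimensional quantum systems, *Commun. Math. Phys.* 289 (2009).

[KK] Y. Kimura, T. Kuwahara, Clustering theorem in 1D long-range interacting systems at arbitrary temperatures, arXiv:2403.11431.

[Ku] Y. Kuramochi, Minimal sufficient statistical experiments on von Neumann algebras, arXiv:1701.03394.

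[LC] L. Le Cam, *Asymptotic Methods in Statistical Decision Theory*, Springer, 1986.

[LN] S. Lahiry, M. Nussbaum, Minimax estimation of low-rank quantum states and their linear functionals, *Bernoulli* 30 (2024).

[NS] M. Nussbaum, A. Szkoła, Asymptotic inference in a stationary quantum time series, arXiv:2512.01026.

[P] D. Petz, Sufficient subalgebras and the relative entropy of states of a von Neumann algebra, *Commun. Math. Phys.* 105 (1986).

[R] Y. Raynaud, On ultrapowers of non commutative $L_p$ spaces, *J. Operator Theory* 48 (2002).

[SZ] W. Song, X.-L. Zong, Quantum incompressibility with a binary classical reference, arXiv:2612.03046.

[Ta] M. Takesaki, *Theory of Operator Algebras II*, Springer, 2003.

[Ts] M. Tsang, Poisson quantum information, *Quantum* 5 (2021), 527.

[W+] L. H. Wolff, M. Christandl, B. Durhuus, C. Hirche, A. Winter, Incompressible quantum information, arXiv:2611.28361.

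[YT] K. Yamaguchi, H. Tajima, Quantifying symmetry breaking with metric adjusted quantum geometric tensors, arXiv:2609.11926.
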